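\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\rp}{\mathbb RP}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\bK}{\mathbf K}
\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bM}{\mathbf M}
\newcommand{\sh}[1]{\subsection*{#1}}

\begin{document}

\title[Maps from infinite-dimensional spaces to the projective plane]{Extensions of maps from infinite-dimensional spaces to the projective plane}
\author{Claude}
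\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that $\rp^2$ is an absolute extensor of an arbitrary metrizable space $X$ if and only if $\dim_{\z_2}X\le 1$ and some finite-dimensional complex with nonzero reduced mod $2$ homology is an absolute extensor of $X$. The analogous result holds for all Moore complexes $M(\z_m,1)$. The proof uses one invariant of $X$ for each prime, its height. Heights and cohomological dimensions decide which finite-dimensional suspensions are absolute extensors of $X$, and for compacta all relations between these invariants are determined.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a metrizable space, and a compactum is a compact metrizable space. For a CW complex $K$ we write $\edim X\le K$, and call $K$ an \emph{absolute extensor} of $X$, if all maps from closed subsets of $X$ to $K$ extend over $X$. For $K=S^n$ this says $\dim X\le n$. For an Eilenberg--Mac Lane complex $K=K(G,n)$ it says that the cohomological dimension $\dim_GX$ is at most $n$.

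Homology is integral unless coefficients are shown. We write $M(G,n)$ for a Moore complex. In particular $M(\z_m,1)$ is a circle with a disk attached by a map of degree $m$, and $M(\z_2,1)=\rp^2$.

The basic link between extension of maps and cohomological dimension was found by Dranishnikov \cite{Dr91} for compacta and carried over to metrizable spaces by Dydak \cite{Dy}.

\begin{theorem}\label{dran}
If $\edim X\le K$, then $\dim_{H_n(K)}X\le n$ for all $n>0$. The converse holds if $K$ is simply connected and $X$ is finite-dimensional.
\end{theorem}

Dydak and Levin obtained the converse for $K=\rp^2$, first for compacta of dimension at most three \cite[Theorem 1.5]{DL1} and then for all finite-dimensional metrizable spaces \cite{DL2}. Their most general result is the following \cite{DL3}.

\begin{theorem}\label{dl}
If $X$ is finite-dimensional and $\dim_{\z_m}X\le1$, then $\edim X\le M(\z_m,1)$.
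\end{theorem}

The argument of \cite[Section 3]{DL2} also applies to an infinite-dimensional $X$ if one already knows that $\edim X\le\Sigma\rp^2$ and that maps to $\rp^2$ extend with values in a fixed $\rp^n$. Some assumption is unavoidable. Levin \cite{Le} constructed a compactum which has $\dim_{\z_m}\le 1$ for all $m$, although no finite complex with nonzero reduced homology is an absolute extensor of it. This leaves the following problem.

\begin{problem}
For which metrizable spaces $X$ does $\dim_{\z_2}X\le1$ imply $\edim X\le\rp^2$?
\end{problem}

Our main result says that the implication can fail only in the extreme way seen in Levin's example.

\begin{theorem}\label{main}
For every metrizable space $X$ and every $m\ge2$ the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\edim X\le M(\z_m,1)$;
\item[(b)] $\dim_{\z_m}X\le1$, and for each prime $p$ dividing $m$ there is a finite-dimensional CW complex $L$ with $\tilde H_*(L;\z_p)\ne0$ and $\edim X\le L$.
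\end{itemize}
\end{theorem}

Theorem \ref{dl} is the case where $L$ is a sphere. Taking $L=\rp^n$, $n\ge 2$, we see that $\edim X\le\rp^n$ always implies $\edim X\le\rp^2$; for $n=3$ this is \cite[Question 1.8]{DL1}. Levin's compactum shows that neither restriction on $L$ can be dropped.

The difficulty in Theorem \ref{main} is that $L$ may be invisible to rational homology, to $K$-theory, and to any finite number of Morava $K$-theories. To measure this, let $\bK(n)$ be the $n$-th Morava $K$-theory at a prime $p$. Define the \emph{type} of a complex $L$ and the \emph{height} of a space $X$ at $p$ by
\begin{align*}
t_p(L)&=\min\{n\ge1:\ \tilde\bK(n)_*(L)\ne0\},\\
h_p(X)&=\min\{t_p(L):\ L\text{ is a finite connected complex and }\edim X\le L\},
\end{align*}
with values in $\{1,2,\dots,\infty\}$. Finite-dimensional spaces have all heights equal to $1$, and Levin's compactum has all heights infinite. For suspensions, heights are exactly what is missing from Theorem \ref{dran} when $X$ is arbitrary.

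\begin{theorem}\label{susp}
Let $K$ be the suspension of a finite-dimensional connected CW complex. Then $\edim X\le K$ if and only if $\dim_{H_n(K)}X\le n$ for all $n>0$ and $h_p(X)\le t_p(K)$ for all primes $p$.
\end{theorem}

For finite $p$-torsion $K$ this is a counterpart in Extension Theory of Bousfield's classification of finite suspensions \cite[Theorem 9.15]{B94}, and the proof uses his methods. The main step toward Theorem \ref{main} is part (b) of the next result: a finite height never exceeds the mod $p$ dimension.

\begin{theorem}\label{gap}
Let $\dim X>0$ and let $p$ be a prime.
\begin{itemize}
\item[(a)] If $\dim_{\z_{(p)}}X=1$, then $h_p(X)=1$. If $\dim_{\z_p}X=\infty$, then $h_p(X)=\infty$.
\item[(b)] If $h_p(X)<\infty$, then $h_p(X)\le\dim_{\z_p}X$.
\item[(c)] If $h_p(X)<\infty$, and $\dim_{\z_{p^\infty}}X=1$ or $\dim_{\z_{(p)}}X=2$, then $h_p(X)=1$.
\end{itemize}
\end{theorem}

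For compacta there are no further relations.

\begin{theorem}\label{real}
Let $Z$ be a compactum with $\dim Z>0$. Suppose that for each prime $p$ a value $h_p\in\{1,2,\dots,\infty\}$ is given which, together with the cohomological dimensions of $Z$, obeys (a)--(c) of Theorem \ref{gap}. Then there is a compactum $X$ with $h_p(X)=h_p$ for all $p$ and $\dim_GX=\dim_GZ$ for all abelian groups $G$.
\end{theorem}

In particular, Theorem \ref{main} has no analogue for $M(\z_p,n)$ with $n\ge2$ (see Proposition \ref{examples}). Theorems \ref{susp} and \ref{gap} also show that a space with $\dim_\z X\le2$ and all heights finite has $\dim X\le2$. By contrast, for each $n\ge2$ Theorem \ref{real} gives a compactum with $\dim_\z X=h_p(X)=n+1$. These extremal examples rest on the disproof of Ravenel's telescope conjecture by Burklund, Hahn, Levy and Schlank \cite{BHLS}, and they could not exist if the conjecture held at height $n$. The paper \cite{BHLS} is used only for Theorem \ref{real}.

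Here are two questions that our results do not settle.

\begin{question}
Does every weakly infinite-dimensional compactum $X$ with $\dim_{\z_p}X<\infty$ have finite height at $p$?
\end{question}

\begin{question}
What replaces Theorem \ref{susp} for finite simply connected complexes that are not suspensions?
\end{question}

\section{Preliminaries}

Let $\cE(X)$ be the class of connected CW complexes $K$ with $\edim X\le K$. CW complexes are absolute neighborhood extensors for metrizable spaces, so extendability of a map depends only on its homotopy class. The class $\cE(X)$ is closed under homotopy retracts, finite products and suspension, and $\cE(X)\subset\cE(Z)$ for $Z$ closed in $X$. We use the standard inequalities
\begin{equation}\label{bock}
\dim_{\z_p}X\le\min\{\dim_{\z_m}X,\ \dim_{\z_{(p)}}X,\ \dim_{\z_{p^\infty}}X+1\}\qquad(p\mid m).
\end{equation}

\sh{Null spaces}

Let $A$ be a connected complex. A connected complex $Y$ is \emph{$A$-null} if the space $\Map_*(A,Y)$ of pointed maps is weakly contractible. Equivalently, all maps $\Sigma^iA\to Y$, $i\ge0$, are null-homotopic. If this holds for every $A$ in a set $\cA$, then $Y$ is \emph{$\cA$-null}. The complex $Y$ built in the next proof is the nullification of Bousfield \cite{B94} and Dror Farjoun \cite{DF}.

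\begin{proposition}\label{null}
Let $\cA\subset\cE(X)$ be a set and let $K$ be a connected complex. If every map from $K$ to an $\cA$-null complex is null-homotopic, then $K\in\cE(X)$.
\end{proposition}

\begin{proof}
We may assume that $\cA$ is closed under suspension. Put $K_0=K$. Form $K_{\alpha+1}$ from $K_\alpha$ by attaching a cone along every cellular map $A\to K_\alpha$, $A\in\cA$, and take unions at limit ordinals. If $\lambda$ is a sufficiently large regular cardinal, each map from a member of $\cA$ to $Y=K_\lambda$ lands in an earlier stage. Hence $Y$ is $\cA$-null and the inclusion $K\to Y$ is null-homotopic. So every map from a closed subset of $X$ to $K$ extends to a map $X\to Y$. It remains to prove the following by induction on $\alpha$.

\smallskip
\emph{If $Z$ is closed in $X$, every map $f:Z\to K_\alpha$ is homotopic in $K_\alpha$, relative to $f^{-1}(K)$, to a map into $K$.}
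\smallskip

Consider $f:Z\to K_{\alpha+1}$. Let $C_j$ be the closed upper halves of the new cones, with bases $A_j\in\cE(X)$. The sets $Z_j=f^{-1}(C_j)$ form a discrete closed family. Extend $f|f^{-1}(A_j)$ to a map $Z_j\to A_j$. As $C_j$ is contractible, this map is homotopic to $f|Z_j$ in $C_j$ relative to $f^{-1}(A_j)$. After these homotopies, slide the image down the cones into $K_\alpha$ and apply the inductive hypothesis.

Now let $\alpha$ be a limit ordinal and $f:Z\to K_\alpha$. Each point of $Z$ has a neighborhood mapped into a finite subcomplex, for otherwise the image of some convergent sequence would meet infinitely many cells. Thus the sets $U_\beta=\operatorname{int}f^{-1}(K_\beta)$, $\beta<\alpha$, cover $Z$. Choose a locally finite open cover $\{V_\beta\}$ with $\overline V_\beta\subset U_\beta$, and functions $u_\beta:Z\to[0,1]$ supported in $V_\beta$ such that the sets $u_\beta^{-1}(1)$ cover $Z$.

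We modify $f$ at each $\beta$ in increasing order. All moves before stage $\beta$ take place inside $K_\beta$, so the current map still sends $\overline V_\beta$ into $K_\beta$. The inductive hypothesis gives a homotopy of its restriction to $\overline V_\beta$. Move the image of each $z\in\overline V_\beta$ along this homotopy for time $u_\beta(z)$. Locally only finitely many stages have any effect. Hence the maps at limit stages are continuous, and so is the concatenated homotopy, of length $\sum_\beta u_\beta(z)$ at $z$. Every point reaches $K$, and stays fixed once it is there.
\end{proof}

\begin{corollary}\label{closure}
The class $\cE(X)$ is closed under wedges, mapping telescopes, and smash products with arbitrary pointed complexes. If $A\to B\to C$ is a cofibration sequence of connected complexes and $A\in\cE(X)$, then $B\in\cE(X)$ if and only if $C\in\cE(X)$.
\end{corollary}

\begin{proof}
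For each $Y$, the class of complexes $A$ for which $Y$ is $A$-null has these closure properties. Apply Proposition \ref{null}.
\end{proof}

We need Bousfield's Key Lemma \cite[Theorem 5.3]{B94}: if $K$ is connected, $Y$ is simply connected, and all components of $\Map_*(K,Y)$ are weakly contractible, then $\Map_*(SP^\infty K,Y)\to\Map_*(K,Y)$ is a weak equivalence. Here $SP^\infty K$ is the infinite symmetric product. It has the homotopy type of the weak product of the complexes $K(H_n(K),n)$, $n>0$.

\begin{proposition}\label{descent}
Let $K$ be the suspension of a connected complex, and let $\dim_{H_n(K)}X\le n$ for all $n>0$. If $\Sigma^kK\in\cE(X)$ for some $k$, then $K\in\cE(X)$.
\end{proposition}

\begin{proof}
By downward induction we may assume $k=1$. Corollary \ref{closure} gives $SP^\infty K\in\cE(X)$. Let $Y$ be null with respect to $\Sigma K$ and $SP^\infty K$. These complexes and $K$ are simply connected, so we may replace $Y$ by its universal cover. The space $\Map_*(K,Y)$ is a loop space whose base component is weakly contractible, so all its components are. By the Key Lemma it is weakly contractible, and Proposition \ref{null} applies.
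\end{proof}

\sh{Stable extensors}

Fix a prime $p$. Let $\bS$ be the sphere spectrum, $\bM$ the mod $p$ Moore spectrum, and $D$ the Spanier--Whitehead dual. Put $\bK(0)=H\q$ and $\bK(\infty)=H\z_p$, and define $t_p$ for spectra as for complexes. A spectrum or complex \emph{of type $n$} will mean a finite one, $V$, with $p$-primary torsion reduced homology and $t_p(V)=n$. We use the following facts; see \cite{HS}.

\begin{itemize}
\item[(H1)] Spectra of every type $n\ge1$ exist. From any one of them, all spectra of type $\ge n$ are obtained by shifts, cofibers and retracts.
\item[(H2)] A spectrum $V$ of type $n$ has a $v_n$-self map $\Sigma^dV\to V$, $d>0$, whose cofiber has type $n+1$. The Bousfield class of its telescope $\bT(n)$ depends only on $n$, and $\bT(n)\wedge V'=0$ if $V'$ has type $>n$.
\item[(H3)] If a map from a finite spectrum to a $p$-local spectrum is zero in $\bK(n)_*$ for all $0\le n\le\infty$, then some smash power of it is null.
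\end{itemize}

Call a CW spectrum $W$ \emph{bounded} if its cells lie in a finite range of dimensions. By the Freudenthal theorem, for large $k$ the spectrum $\Sigma^kW$ is the suspension spectrum of a complex $W_k$ in the stable range. This complex is unique up to homotopy, and maps of bounded spectra desuspend as well. Call $W$ a \emph{stable extensor} of $X$ if $W_k\in\cE(X)$ for large $k$.

\begin{proposition}\label{thick}
Stable extensors of $X$ are closed under shifts, cofibers, retracts, and smash products with bounded spectra. A spectrum of type $n$ is a stable extensor of $X$ if and only if $h_p(X)\le n$.
\end{proposition}

\begin{proof}
The first statement follows from Corollary \ref{closure}. If $L\in\cE(X)$ is finite and $t_p(L)=h_p(X)<\infty$, then $L\wedge\bM$ is a stable extensor of type $h_p(X)$, and (H1) applies. The converse is immediate from the definition of $h_p(X)$.
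\end{proof}

\sh{Eilenberg--Mac Lane complexes and $\bT(n)$-local spectra}

Fix $n\ge1$ and put $R_r=L_{\bT(n)}\Sigma^\infty_+K(\z_{p^r},n)$, so that $R_0=L_{\bT(n)}\bS$. Carmeli, Schlank and Yanovski \cite{CSY} proved that the surjection $\z_{p^r}\to\z_{p^{r-1}}$ induces the first projection of a splitting $R_r\simeq R_{r-1}\times C_r$. They also proved that $C_r$, the $p^r$-th cyclotomic extension, is a Galois extension of $R_0$ with group $(\z_{p^r})^\times$. The infinite cyclotomic extension $C_\infty$ is the $\bT(n)$-local colimit of the $C_r$ along the maps induced by $\z_{p^r}\subset\z_{p^{r+1}}$.

For every $p$ and every $n\ge2$ there is a $\bT(n)$-local spectrum which is not local with respect to $C_\infty$ in the $\bT(n)$-local category \cite[Section 1.1 and Theorem 6.25]{BHLS}. The fiber $N$ of its localization map satisfies
\begin{equation}\label{tel}
N\wedge\bT(n)\ne0,\qquad N\wedge\bT(n)\wedge C_\infty=0.
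\end{equation}

\begin{proposition}\label{detect}
Suppose that $A=K(\z_p,n)$, or that $n=1$ and $A$ is $K(\z_{p^\infty},1)$ or $K(\z_{(p)},2)$. If $\Phi$ is a $\bT(n)$-local spectrum and $\tilde\Phi^*(A)=0$, then $\Phi=0$.
\end{proposition}

\begin{proof}
In the first case $L_{\bT(n)}\Sigma^\infty A\simeq C_1$. The spectrum $R_0$ is the homotopy fixed point spectrum of $C_1$ under a group of order prime to $p$, so it is a retract of $C_1$. Hence $\pi_*\Phi$ is a direct summand of $\tilde\Phi^{-*}(A)$.

In the second case $\Phi$ is $\bK(1)$-local, because the telescope conjecture holds at height one \cite{Ma,Mi81}. The maps $K(\z_{p^\infty},1)\to K(\z_{(p)},2)\leftarrow\mathbb CP^\infty$ are mod $p$ homology equivalences, so $\tilde\bK(1)_*(A)\ne0$. Thus the $\bK(1)$-local spectra $W$ with $\Phi^*(W)=0$ form a nonzero localizing subcategory. By \cite[Theorem 7.5]{HoS} the only such subcategory is the whole $\bK(1)$-local category. It contains $\Phi$, so $\Phi=0$.
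\end{proof}

\begin{proposition}\label{blind}
Let $n\ge2$ and $E=N\wedge\bT(n)$, with $N$ as in \eqref{tel}. Then $\tilde E_*(K(\z_{p^\infty},n))=0$. Moreover $E_*(V)\ne0$ for $V$ of type $n$, and $E_*(V')=0$ for $V'$ of type $n+1$.
\end{proposition}

\begin{proof}
Let $\mu$ be the self-map of $K(\z_{p^\infty},n)$ induced by multiplication by $p$. It is the colimit of the maps induced by the surjections $\z_{p^r}\to\z_{p^{r-1}}$, so the fiber of $L_{\bT(n)}\Sigma^\infty_+\mu$ is $C_\infty$. By \eqref{tel}, $\mu$ is an $E_*$-isomorphism. Its mapping telescope is contractible, since $\z_{p^\infty}[1/p]=0$. This proves the first statement. The others follow from (H2), because $\bT(n)\wedge V$ is again the telescope of a $v_n$-self map of a spectrum of type $n$.
\end{proof}

\section{Proof of Theorem \ref{susp}}

The following lemma adapts the Hopkins--Smith proof of (H1) to spectra that may have infinitely many cells.

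\begin{lemma}\label{bounded}
Let $W$ be a bounded spectrum. Then $t_p(W)<\infty$ if and only if $H_*(W;\z_p)\ne0$. The spectrum $W\wedge\bM$ is a stable extensor of $X$ if and only if $h_p(X)\le t_p(W)$.
\end{lemma}

\begin{proof}
For spectra with cells in a fixed range of length less than $2p^n-2$, the Atiyah--Hirzebruch spectral sequence gives a natural isomorphism
\begin{equation}\label{ahss}
\bK(n)_*(-)\cong H_*(-;\z_p)\otimes\bK(n)_*.
\end{equation}
Also, a mod $p$ acyclic bounded spectrum is $\bK(n)$-acyclic for all $n\ge1$. This proves the first statement. Put $U=W\wedge\bM$ and $t=t_p(W)=t_p(U)$. If $t=\infty$, then $U=0$ and there is nothing to prove. So let $t<\infty$, and shift $W$ so that the cells of $W$ and $U$ lie in dimensions $0,\dots,b$.

For a finite set $J\subset\{1,2,\dots,\infty\}$ let $\hat F_J\to\bS$ be the fiber of the unit map
\[
\bS\longrightarrow\prod_{n\in J}\tau_{\ge-b-2}\bK(n),
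\]
where $\tau$ denotes Postnikov truncation. The homotopy groups of $\hat F_J$ are finitely generated and vanish below degree $-b-3$. So we may take $\hat F_J$ to have finitely many cells in each dimension and none below $-b-3$. Let $f:F_J\to\bS$ be the restriction to the $b$-skeleton. Then $F_J$ is finite and $\bK(n)_*f=0$ for $n\in J$.

\smallskip
\emph{Suppose $U$ is a stable extensor.} Choose $s>t$ with $2p^s-2>2b+3$ and put $J=\{t,\dots,s,\infty\}$. By \eqref{ahss}, $\bK(n)_*f=0$ for all $t\le n\le\infty$.

Bousfield \cite{B99} proved that a $\bK(n+1)$-acyclic space is $\bK(n)$-acyclic for $n\ge1$. Hence $\bK(n)_*U\ne0$ for all $n\in J$. Choose a finite subspectrum $U_0\subset U$ whose inclusion is nonzero in $\bK(n)_*$ for all $n\in J$. Let $\eta:\bS\to B=DU_0\wedge U$ be the adjoint map and let $\iota:I\to\bS$ be its fiber. The cells of $I$ lie in dimensions $-b-1,\dots,b$.

For $n\in J$ the map $\bK(n)_*\eta$ is nonzero, and hence injective because $\bK(n)_*$ is a graded field. Therefore the composite $I\to\bS\to\bK(n)$ is null. By the connectivity of $I$, so is $I\to\bS\to\tau_{\ge-b-2}\bK(n)$. Thus $\iota$ lifts to $\hat F_J$, and by cellular approximation it factors through $f$.

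Let $V$ have type $t$, and consider the ring spectrum $R=DV\wedge V$. The composite $F_J\to\bS\to R$ is zero in every $\bK(n)_*$, since $\bK(n)_*R=0$ for $n<t$. By (H3), $F_J^{\wedge k}\to\bS\to R$ is null for some $k$. This means that $f^{\wedge k}\wedge1_V$ is null, and so is $\iota^{\wedge k}\wedge1_V$. Hence $V$ is a retract of $Q\wedge V$, where $Q$ is the cofiber of $\iota^{\wedge k}$. The spectrum $Q$ has a finite filtration with quotients $I^{\wedge j}\wedge DU_0\wedge U$, $0\le j<k$. By Proposition \ref{thick}, $V$ is a stable extensor and $h_p(X)\le t$.

\smallskip
\emph{Suppose $h_p(X)\le t$.} This time put $J=\{1,\dots,t-1\}$. For $n\in J$ we have $W\wedge\bK(n)=0$, so
\[
W\wedge\tau_{\ge-b-2}\bK(n)\simeq\Sigma^{-1}W\wedge\tau_{<-b-2}\bK(n).
\]
The right side has no homotopy in nonnegative degrees, so every map from $W$ to it is null. Thus the identity of $W$ lifts to $W\wedge\hat F_J$, and by cellular approximation to $W\wedge F_J$. Iterating, we see that $1_W\wedge f^{\wedge k}$ has a right inverse for every $k$.

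Let $L^f$ be the finite localization of $p$-local spectra that annihilates the spectra of type $t$ \cite{Mi92}. It is smashing, its values are $\bK(n)$-acyclic for $t\le n\le\infty$, and the fiber of $\bM\to L^f\bM$ is a filtered colimit of finite spectra that are zero or of type $\ge t$. Put $R=L^f(D\bM\wedge\bM)$. This ring spectrum is also rationally acyclic, so $F_J\to\bS\to R$ is zero in every $\bK(n)_*$. By (H3), for some $k$ the map
\[
f^{\wedge k}\wedge1_\bM:F_J^{\wedge k}\wedge\bM\longrightarrow\bM
\]
becomes null in $L^f\bM$. It therefore factors through a spectrum $V$ of type $\ge t$. Smashing with $W$, we find that $U$ is a retract of $W\wedge V$. By Proposition \ref{thick}, $U$ is a stable extensor.
\end{proof}

\begin{corollary}\label{fdim}
If $L$ is a finite-dimensional complex and $\edim X\le L$, then $h_p(X)\le t_p(L)$.
\end{corollary}

\begin{proof}
The spectrum $L\wedge\bM$ is a stable extensor of $X$.
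\end{proof}

\begin{proof}[Proof of Theorem \ref{susp}]
The conditions are necessary by Theorem \ref{dran} and Corollary \ref{fdim}. Assume that they hold.

The wedge $A=\bigvee_{n>0}K(H_n(K),n)$ belongs to $\cE(X)$, and so does $A\wedge B$ for every pointed complex $B$. By the K\"unneth formula, $H_n(K\wedge B)$ is isomorphic to a direct summand of $H_n(A\wedge B)$. So Theorem \ref{dran} gives
\begin{equation}\label{kb}
\dim_{H_n(K\wedge B)}X\le n\qquad\text{for all $n>0$ and all $B$.}
\end{equation}

By Lemma \ref{bounded}, for each $p$ some suspension of $K\wedge M(\z_p,1)$ lies in $\cE(X)$. By \eqref{kb} and Proposition \ref{descent}, $K\wedge M(\z_p,1)$ itself does. The complex $M(\q/\z,3)$ is built from the complexes $M(\z_p,3)$ by extensions in cofibration sequences, telescopes and a wedge. Hence $K\wedge M(\q/\z,3)\in\cE(X)$ by Corollary \ref{closure}.

The complex $K\wedge M(\q,2)$ is a simply connected rational suspension, so it is a wedge of complexes $M(\q,n)$. By \eqref{kb}, $\dim_\q X\le n$ for each $n$ that occurs. Now $\Sigma M(\q,n)$ is $K(\q,n+1)$ for $n$ even and $\Sigma K(\q,n)$ for $n$ odd. Hence $K\wedge M(\q,3)\in\cE(X)$. The cofibration sequence
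\[
K\wedge M(\q,3)\longrightarrow K\wedge M(\q/\z,3)\longrightarrow\Sigma^4K
\]
gives $\Sigma^4K\in\cE(X)$, and Proposition \ref{descent} gives $K\in\cE(X)$.
\end{proof}

\section{Proofs of Theorems \ref{gap} and \ref{main}}

\begin{lemma}\label{step}
Let $n$ and $A$ be as in Proposition \ref{detect}. If $A\in\cE(X)$ and $h_p(X)\le n+1$, then $h_p(X)\le n$.
\end{lemma}

\begin{proof}
By (H2) there is a complex $V$ of type $n$ with a $v_n$-self map $v:\Sigma^dV\to V$. Its cofiber $C$ has type $n+1$. By Proposition \ref{thick} we may assume, after suspending, that $C\in\cE(X)$.

Let $Y$ be $\{A,C\}$-null. The fiber of $v^*:\Map_*(V,Y)\to\Map_*(\Sigma^dV,Y)$ over the base point is weakly contractible. So for $Q=\Map_*(\Sigma V,Y)$ the map $v$ induces a weak equivalence $Q\to\Omega^dQ$. This makes $Q$ the zeroth space of an $\Omega$-spectrum $\Phi$ with $\Sigma^d\Phi\simeq\Phi$. It is the value at $Y$ of the telescopic functor of Bousfield and Kuhn associated with $\Sigma v$, and the values of this functor are $\bT(n)$-local \cite[Theorem 1.1]{Ku}.

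The space $\Map_*(A,Q)\cong\Map_*(\Sigma V,\Map_*(A,Y))$ is weakly contractible. Thus $\tilde\Phi^i(A)=0$ for $i\le0$, and by periodicity for all $i$. Proposition \ref{detect} gives $\Phi=0$, so $Y$ is $\Sigma V$-null. By Proposition \ref{null}, $\Sigma V\in\cE(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
(a) The complex $K(\z_{(p)},1)$ is a two-dimensional telescope of circles and has $t_p=1$. So the first statement follows from Corollary \ref{fdim}. If $h_p(X)<\infty$, there is $L\in\cE(X)$ with $\tilde H_*(L;\z_p)\ne0$. Then $L\wedge M(\z_p,1)\in\cE(X)$ has a nonzero $\z_p$-vector space among its homology groups, and $\dim_{\z_p}X<\infty$ by Theorem \ref{dran}.

(b) We have $K(\z_p,n)\in\cE(X)$ for all $n\ge\dim_{\z_p}X\ge1$. Apply Lemma \ref{step} for decreasing values of $n$.

(c) By \eqref{bock} and (b), $h_p(X)\le2$. Apply Lemma \ref{step} with $n=1$.
\end{proof}

It remains to pass from $M(\z_p,2)$ to $M(\z_m,1)$. For $m=2$ a closely related step is carried out geometrically in \cite{DL2}.

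\begin{lemma}\label{last}
If $M(\z_p,2)$ and $K(\z_p,1)$ belong to $\cE(X)$ for each prime $p$ dividing $m$, then $M(\z_m,1)\in\cE(X)$.
\end{lemma}

\begin{proof}
Let $Y$ be null with respect to all these complexes, put $\pi_n=\pi_n(Y)$, and let $p$ divide $m$. The space $\Map_*(M(\z_p,2),Y)$ is the fiber of the $p$-th power map of $\Omega^2Y$. So multiplication by $p$ is injective on $\pi_2$ and bijective on $\pi_n$ for $n\ge3$.

An element of $H^2(\z_p;\pi_2)=\pi_2/p\pi_2$, with trivial action, is a map $K(\z_p,1)\to K(\pi_2,2)$. It lifts through the Postnikov tower to the universal cover of $Y$, since the obstruction groups $H^{n+1}(\z_p;\pi_n)$, $n\ge3$, vanish. The lift is null-homotopic in $Y$, hence in the cover. Therefore $\pi_2/p\pi_2=0$.

Now $H^{n+1}(\z_p;\pi_n)=0$ for all $n\ge2$ and for every action of $\z_p$ on $\pi_n$. By obstruction theory, every homomorphism $\z_p\to\pi_1$ is induced by a map $K(\z_p,1)\to Y$, and so is trivial. Thus $\pi_1$ has no element of order $p$.

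Consequently a map $M(\z_m,1)\to Y$ is null-homotopic on the circle, and factors up to homotopy through the collapse $M(\z_m,1)\to S^2$. The resulting element of $\pi_2$ is divisible by $m$, so the map is null-homotopic. Apply Proposition \ref{null}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (a) holds, then (b) follows from Theorem \ref{dran}, with $L=M(\z_m,1)$.

Assume (b). The case $\dim X\le0$ is trivial, so let $\dim X>0$, and let $p$ divide $m$. By Corollary \ref{fdim} and Lemma \ref{bounded}, $h_p(X)\le t_p(L)<\infty$. By \eqref{bock}, $\dim_{\z_p}X=1$. Theorem \ref{gap}(b) gives $h_p(X)=1$, and then Theorem \ref{susp} gives $M(\z_p,2)\in\cE(X)$. Lemma \ref{last} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{real}}

The next lemma is a form of Dranishnikov's construction \cite{Dr88}, as developed by Dydak and Walsh \cite{DW} and Levin \cite{Le}. Say that $Y$ is \emph{phantom-free} if a map from a countable polyhedron to $Y$ is null-homotopic whenever its restrictions to all finite subpolyhedra are.

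\begin{lemma}\label{build}
Let $\cA$ be a countable set of countable connected complexes and let $V$ be a finite connected complex. Suppose there is an essential map from $\Sigma V$ to a phantom-free $\cA$-null complex $Y$. Then there is a compactum $X$ with $\cA\subset\cE(X)$ and $V\notin\cE(X)$.
\end{lemma}

\begin{proof}
We may assume that $V$ and the members of $\cA$ are polyhedra. Let $P$ be a finite polyhedron with an essential map $g:P\to Y$. Let $\varphi:N\to A$ be a PL map from a subpolyhedron of $P$ to some $A\in\cA$. Extend $\varphi$ to a PL map on a regular neighborhood $U$ of $N$, and let $C$ be the closure of $P\setminus U$. Put
\[
P''=\operatorname{graph}(\varphi)\cup(C\times A)\subset P\times A,
\]
with projection $\pi:P''\to P$. Then $P''$ is the union of $U$ and $C\times A$ along a copy of $U\cap C$, while $P$ is the union of $U$ and $C$ along $U\cap C$. Since $Y$ is $A$-null, $\Map(C,Y)\to\Map(C\times A,Y)$ is a weak equivalence. Hence so is $\Map(P,Y)\to\Map(P'',Y)$. Thus $g\pi$ is essential, and it remains essential on some finite subpolyhedron $P'\subset P''$. The projection $P'\to A$ extends $\varphi\pi|P'\cap\pi^{-1}(N)$.

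Starting with $P_0=\Sigma V$, repeat this step to get a sequence of finite polyhedra and PL maps $P_0\leftarrow P_1\leftarrow\cdots$ in which all composites $P_i\to Y$ are essential. For each $i$ there are countably many homotopy classes of maps from subcomplexes of iterated barycentric subdivisions of $P_i$ to members of $\cA$. By a diagonal enumeration, arrange that the pullback of a representative of each class is treated at some later step.

Let $X=\varprojlim P_i$. Any map from a closed subset of $X$ to $A\in\cA$ is homotopic to the restriction of one of these pullbacks, so it extends over $X$. The map $X\to\Sigma V$ is essential, since otherwise some $P_i\to\Sigma V$ would be null-homotopic. If $V$ were in $\cE(X)$, this map could be pushed off one of the two cones of $\Sigma V$ and would be null-homotopic.
\end{proof}

\begin{proposition}\label{examples}
In each of the following cases there is a compactum $X$ with $\dim_{\z[1/p]}X\le1$, $\edim X\le A$ and $h_p(X)=h$:
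\begin{itemize}
\item[(i)] $h=\infty$ and $A=K(\z_p,1)$;
\item[(ii)] $2\le h<\infty$ and $A=K(\z_p,h)$;
\item[(iii)] $3\le h<\infty$ and $A=K(\z_{p^\infty},h-1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $B=K(\z[1/p],1)=M(\z[1/p],1)$.

(i) This is a variant of Levin's example. Let $V=M(\z_p,2)$ and $Y=\Sigma V$. The homotopy groups of $Y$ are finite $p$-groups. So $Y$ is $B$-null by obstruction theory, and phantom-free by the Milnor $\lim^1$ sequence. It is $A$-null by Miller's theorem \cite{Mi84} that finite connected complexes are $K(\z_p,1)$-null. Lemma \ref{build} gives $X$ with $A,B\in\cE(X)$ and $V\notin\cE(X)$. Then $M(\z_p,1)\notin\cE(X)$, and $h_p(X)=\infty$ by Theorem \ref{main}.

(ii), (iii) Put $n=h-1$. In case (ii) let $E=\bK(n)$; then $\tilde E_*(A)=0$ by Ravenel and Wilson \cite{RW} (see \cite[Appendix]{JW} for $p=2$). In case (iii) let $E$ be the spectrum of Proposition \ref{blind}. Choose an $h$-connected suspension $V$ of type $n$ and a connected complex $V'$ of type $h$. In both cases $\tilde E_*$ vanishes on $\cA=\{A,B,V'\}$, and $\tilde E_j(\Sigma V)\ne0$ for some $j$.

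Let $Y$ be the base component of the complex representing $\Hom(\tilde E_j(-),\q/\z)$. It is $\cA$-null and receives an essential map from $\Sigma V$. It is phantom-free because homology commutes with directed unions. Take $X$ from Lemma \ref{build}. Since $V'\in\cE(X)$, we have $h_p(X)\le h$. Since $\dim_{\z_p}X\le h$, the complex $V$ satisfies the cohomological conditions of Theorem \ref{susp}. But $V\notin\cE(X)$, so $h_p(X)>n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
We use the following facts about compacta; see \cite{Dr}. All cohomological dimensions are determined by those for the Bockstein groups $\q$, $\z_{(p)}$, $\z_p$, $\z_{p^\infty}$. Besides \eqref{bock} one has
\[
\dim_{\z_{p^\infty}}\le\dim_{\z_p},\qquad\dim_{\z_{(p)}}\le\max\{\dim_\q,\ \dim_{\z_{p^\infty}}+1\}.
\]
Finally, by Dranishnikov's realization theorem, every compactum has the same cohomological dimensions as one that is a countable union of finite-dimensional compacta. So we may assume that $Z$ is such a union $\bigcup_iZ_i$.

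If $h_p=1$, let $X_p$ be a point. Otherwise take $X_p$ from Proposition \ref{examples} with $h=h_p$, as in the table. The last three columns are upper bounds for the dimensions of $X_p$.
\[
\begin{array}{c|c|ccc}
&\text{case}&\z_{p^\infty}&\z_p&\z_{(p)}\\ \hline
h_p=\infty&\text{(i)}&1&1&2\\
h_p=2&\text{(ii)}&2&2&3\\
3\le h_p<\infty&\text{(iii)}&h_p-1&h_p&h_p
\end{array}
\]
These bounds do not exceed the corresponding dimensions of $Z$. This follows from condition (a) in the first row, from (b), (c) and \eqref{bock} in the second, and from (b) and \eqref{bock} in the third. The remaining Bockstein groups $G$ are $\z[1/p]$-modules, so $\dim_GX_p\le1\le\dim_GZ$. In particular $h_q(X_p)=1$ for $q\ne p$, by Theorem \ref{gap}(a).

Let $X$ be the one-point compactification of the disjoint union of $Z$ and all the $X_p$. By the countable sum theorem,
\[
\cE(X)=\bigcap_i\cE(Z_i)\cap\bigcap_p\cE(X_p).
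\]
Hence $X$ has the same cohomological dimensions as $Z$, and $h_p(X)\ge h_p(X_p)=h_p$.

Suppose $h_p<\infty$. Then $d=\dim_{\z_p}X$ is finite by (a). Let $V$ be a $d$-connected suspension of type $h_p$ at $p$. It belongs to each $\cE(Z_i)$ by Theorem \ref{dran}, and to each $\cE(X_q)$ by Theorem \ref{susp}. So $V\in\cE(X)$ and $h_p(X)\le h_p$.
\end{proof}

The failure of the telescope conjecture is necessary for Theorem \ref{real}. If the conjecture held at height $n$, the second part of the proof of Proposition \ref{detect} would apply to $A=K(\z,n+1)$, which is not $\bK(n)$-acyclic \cite{RW}. Lemma \ref{step} would then exclude $\dim_\z X=h_p(X)=n+1$.

\end{document}
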